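\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\conv}{\operatorname{conv}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\relint}{\operatorname{relint}}
\newcommand{\Flt}{\operatorname{Flt}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{Hilbert's third problem for lattice polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two lattice $d$-polytopes have the same Ehrhart polynomial if and only if one can be cut into finitely many relatively open rational simplices that are reassembled into the other by affine unimodular maps. This answers, for lattice polytopes, a question of Kantor and of Haase and McAllister. The answer was known for $d\le 3$. The pieces can be taken unimodular with respect to $\frac1D\Z^d$, where $D$ depends only on $d$.

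We also disprove the conjecture of Haase and McAllister that a rational polytope with polynomial Ehrhart function can always be reassembled into lattice simplices.

The method is to regard sets as lifts of their projections and to argue fiber by fiber.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{lattice polytope} is the convex hull of finitely many points of $\Z^d$. Its basic invariant is the \emph{Ehrhart polynomial} $L_P(t)=|P\cap\frac1t\Z^d|$, which is a counting function in combinatorics and a Hilbert polynomial in toric geometry. The group
\[
G:=\GL_d(\Z)\ltimes\Z^d
\]
of \emph{unimodular maps} preserves every lattice $\frac1t\Z^d$. Hence $L_P$ is unchanged if we cut $P$ into pieces and move each of them by its own element of $G$.

\begin{definition}
Two sets $A,B\subset\R^d$ are \emph{equidecomposable}, written $A\sim B$, if there are relatively open rational simplices $T_1,\dots,T_r$ and maps $g_1,\dots,g_r\in G$ with
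\[
A=T_1\sqcup\dots\sqcup T_r,\qquad B=g_1(T_1)\sqcup\dots\sqcup g_r(T_r).
\]
\end{definition}

Hilbert's third problem for the unimodular group asks whether the Ehrhart function is the only obstruction to equidecomposability, or whether there is also something like a Dehn invariant. It goes back to Kantor~\cite{Kantor} and was put in this form by Haase and McAllister~\cite{HM}. Let us call a simplex \emph{$\frac1D$-unimodular} if its $D$-th dilation is a unimodular lattice simplex. The following was known:
\begin{itemize}
\item Lattice polygons with the same Ehrhart polynomial are equidecomposable, by a theorem of Greenberg~\cite{Greenberg}.

\item Erbe, Haase and Santos~\cite{EHS} proved the same for lattice $3$-polytopes, with $\frac12$-unimodular pieces. Their proof rests on White's classification of empty tetrahedra. Abney-McPeek et al.~\cite{Abney} conjectured that it holds in every dimension, with $\frac1{(d-1)!}$-unimodular pieces.

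\item Two weaker statements hold in all dimensions. Lattice polytopes with the same Ehrhart polynomial become equidecomposable after a suitable set is added to both, by Betke and Kneser~\cite{BK}. They also become equidecomposable after a suitable dilation, by the Knudsen--Mumford--Waterman theorem~\cite{KKMS} (see~\cite{HM}), and even after every sufficiently large dilation, by a theorem of Liu~\cite{Liu}.

\item For \emph{rational} polygons the Ehrhart function is not the only obstruction, as shown by Turner and Wu~\cite{TW}.
\end{itemize}

To our knowledge, the problem for lattice polytopes was open in every dimension $d\ge4$. We solve it, and we also obtain a common denominator for the pieces:

\begin{theorem}[Corollary~\ref{coro:qualitative} and Theorem~\ref{thm:uniform}]
\label{thm:main}
For each $d$ there is a positive integer $D(d)$ such that the following are equivalent for lattice $d$-polytopes $P,Q\subset\R^d$:
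\begin{enumerate}
\item $P$ and $Q$ have the same Ehrhart polynomial.
\item $P$ and $Q$ are equidecomposable.
\item $P$ and $Q$ are equidecomposable with $\frac1{D(d)}$-unimodular pieces.
\end{enumerate}
\end{theorem}

The implications $(3)\Rightarrow(2)\Rightarrow(1)$ are clear, as is the case $d=1$. We assume $d\ge2$ from now on.

The proof also gives a normal form. Write $L_P(t)=\sum_{i=0}^d h_i^*\binom{t+d-i}{d}$. The $h^*_i$ are nonnegative integers with $h_0^*=1$, and their sum is the normalized volume of $P$ (see, e.g.,~\cite{BR}).

\begin{corollary}
Every lattice $d$-polytope is equidecomposable with a disjoint union of half-open unimodular lattice $d$-simplices, of which exactly $h_i^*$ have $i$ facets removed.
\end{corollary}

\begin{proof}
A unimodular $d$-simplex with $i$ facets removed contains $\binom{t+d-i}{d}$ points of $\frac1t\Z^d$. So Corollary~\ref{coro:qualitative} applies.
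\end{proof}

Some rational polytopes have a polynomial Ehrhart function without being lattice polytopes. Haase and McAllister~\cite{HM} conjectured that this \emph{quasi-period collapse} always comes from an equidecomposition with a union of lattice simplices. It does not:

\begin{theorem}[Section~\ref{sec:collapse}]
\label{thm:collapse}
There is a rational convex polygon whose Ehrhart function is a polynomial and which is not equidecomposable with any disjoint union of relatively open lattice simplices.
\end{theorem}

Our approach to the common denominator in Theorem~\ref{thm:main} draws on the work of Blanco, Haase, Hofmann and Santos~\cite{BHHS} on polytopes with a fixed number of lattice points. They treat an infinite family of polytopes as \emph{lifts} of finitely many polytopes of lower dimension, consider lifts modulo the unimodular maps that preserve fibers, and bound the volume of a lift in terms of its fibers. The maps that move pieces in Lemma~\ref{lemma:cavalieri} also preserve fibers. We use the point of view of~\cite{BHHS} in Section~\ref{sec:dissections}, where finiteness of the list of bases, together with the flatness of hollow bodies in the fibers, replaces the classification of empty simplices and bounds the denominators.

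The paper is organized as follows. In Section~\ref{sec:comparison} we prove a Cavalieri principle for lifts and deduce a criterion for one set to be equidecomposable with a subset of another (Theorem~\ref{thm:comparison}). In Section~\ref{sec:cancellation} we use it to cancel the added set in the theorem of Betke and Kneser, which gives $(1)\Rightarrow(2)$. In Section~\ref{sec:dissections} we cut lattice polytopes into lifts of small polytopes of higher and higher dimension. Section~\ref{sec:denominator} combines these results to give $(1)\Rightarrow(3)$. Section~\ref{sec:collapse} proves Theorem~\ref{thm:collapse}.

We leave two questions open.

\begin{question}
How small can $D(d)$ be? Our proof gives no explicit value, so it does not decide whether the value $(d-1)!$ proposed in~\cite{Abney} works. One has $D(d)\ge d/2$ by~\cite[Example~1.2]{SZ}.
\end{question}

\begin{question}
Can the piecewise unimodular bijection $P\to Q$ in part $(2)$ of Theorem~\ref{thm:main} always be chosen continuous?
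\end{question}

\section{Lifts and the comparison of polyhedral sets}
\label{sec:comparison}

\subsection*{Polyhedral sets and denominators}

A \emph{polyhedral set} is a finite union of relatively open rational simplices in $\R^d$. The union can always be made disjoint. Polyhedral sets are closed under finite unions, intersections, differences, closures and interiors. In particular, allowing arbitrary polyhedral sets as pieces does not change the relation $\sim$, and it is an equivalence relation.

We write $A+B$ for the union of disjoint integer translates of $A$ and $B$. This is well defined up to $\sim$, and makes the equivalence classes into a commutative monoid. (Minkowski sums of polytopes occur only in Section~\ref{sec:dissections}, where this operation is not used.) We write $A\preceq B$ if $A$ is equidecomposable with a subset of $B$. Equivalently, $B\sim A+F$ for some polyhedral set $F$.

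The \emph{denominator} of a rational point $x$ is the least $N\ge1$ with $Nx\in\Z^d$. The points of denominator $N$ form one orbit of $G$: since $d\ge2$, an integer translation of $x$ makes $Nx$ primitive. Let $\nu_N(A)$ be the number of points of denominator $N$ in $A$, and let $\vol$ denote Euclidean volume. Both are additive and invariant under $\sim$.

\begin{lemma}
\label{lemma:count}\
\begin{enumerate}
\item If $A$ has nonempty interior, there is an $\varepsilon>0$ with $\nu_N(\inte A)\ge\varepsilon N^d$ for all large $N$.
\item There is an $N_1=N_1(d)$ such that $\nu_N(T)\ge d!\vol(T)$ for every lattice $d$-simplex $T$ and every $N>N_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a set $X$ put $L_X(t)=|X\cap\frac1t\Z^d|$. Then
\[
\nu_N(X)\ge L_X(N)-\sum_{j\mid N,\ j\ge2}L_X(N/j).
\]
If $L_X(t)=\vol(X)\,(t^d+O(t^{d-1}))$, then $\sum_{j\ge2}j^{-2}<\frac23$ gives
\[
\nu_N(X)\ge\vol(X)\left(\tfrac13N^d-O(N^{d-1}\log N)\right).
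\]
For (1) apply this to a cube in $\inte A$. For (2) apply it to $T$. The implied constants then depend only on $d$, because $h_i^*\ge0$ gives $\binom td\le L_T(t)/(d!\vol T)\le\binom{t+d}d$.
\end{proof}

\begin{definition}
A polyhedral set $A$ \emph{reaches} $N$ if the closure of $\inte A$ contains a point of denominator $N$. It is \emph{rich} if it reaches every $N\ge1$.
\end{definition}

The closure of $\inte A$ is the union of the closures of the $d$-simplices in any decomposition of $A$. Hence a finite union reaches $N$ if and only if one of its members does, and reaching $N$ is invariant under $\sim$. A set with nonempty interior reaches all but finitely many $N$, by Lemma~\ref{lemma:count}. A set containing the interior of a lattice $d$-simplex is rich, since every denominator occurs on a lattice segment.

\subsection*{Moving a lift along its fibers}

A \emph{lattice projection} is a linear map $\pi:\R^d\to\R^m$ with $\pi(\Z^d)=\Z^m$. We call $X$ a \emph{lift} of $\pi(X)$. For a primitive $v\in\Z^d$, fix a lattice projection $\pi_v:\R^d\to\R^{d-1}$ with kernel $\R v$. For a polyhedral set $X$ and $y\in\R^{d-1}$ put
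\[
\lambda_v(X,y):=\sum_{z\in\Z^{d-1}}\operatorname{length}\left(X\cap\pi_v^{-1}(y+z)\right),
\]
where lengths are normalized so that $v$ has length one.

The next lemma says that a lift with shorter fibers fits into a lift with longer fibers, once we stay away from finitely many of its fibers.

\begin{lemma}
\label{lemma:cavalieri}
Let $K$ be a compact polyhedral set and $U$ an open one, with
\[
\sup_y\lambda_v(K,y)<\inf_y\lambda_v(U,y).
\]
Then there is an integer $q\ge1$ such that $K'\preceq U$ for every compact polyhedral set $K'\subset K$ disjoint from $\pi_v^{-1}(\frac1q\Z^{d-1})$.
\end{lemma}

\begin{proof}
Choose coordinates in which $\pi=\pi_v$ forgets the last coordinate. Call the two sides of the hypothesis $\alpha<\beta$. There is an $n$ such that, for every $y$, the parts of $K$ and of $U$ lying over $y+\Z^{d-1}$ consist of at most $n$ intervals each. Choose $s>0$ so small that
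\[
\frac\alpha s+n\le\frac\beta{s+s^2}-n.
\]
Choose an integer $M>s^{-2}$ and put $q=M!$.

Fix $y\notin\frac1q\Z^{d-1}$. The group $\Gamma_y=\Z+\Z y_1+\dots+\Z y_{d-1}$ is either dense in $\R$ or equal to $\frac1N\Z$ with $N>M$. So it meets every open interval of length $s^2$. By the choice of $s$, we can cover the part of $K$ over $y+\Z^{d-1}$ by closed vertical intervals $I_1,\dots,I_r$ of length $s$, and find the same number of disjoint open vertical intervals $J_1,\dots,J_r\subset U$ of length $s+s^2$ over $y+\Z^{d-1}$. Consider the unimodular maps
\[
(x,t)\longmapsto(x+z,\ t+\langle a,x\rangle+b),\qquad z,a\in\Z^{d-1},\ b\in\Z.
\]
They carry any fiber over $y+\Z^{d-1}$ to any other, with any prescribed vertical shift in $\Gamma_y$. Hence one of them, say $g_i$, maps $I_i$ into $J_i$.

The sets $g_i(I_i)$ are disjoint compact subsets of $U$. So there are open rational boxes $B_i\supset I_i$ such that the $g_i(B_i)$ are disjoint and lie in $U$. Let $W_y=\bigcup_iB_i$. Using $g_i$ on $B_i\setminus\bigcup_{j<i}B_j$, we get a piecewise unimodular injection $\varphi_y:W_y\to U$ that preserves the projection modulo $\Z^{d-1}$. The set $\pi(K\setminus W_y)+\Z^{d-1}$ is closed and does not contain $y$. Let $O_y$ be an open rational box around $y$ disjoint from it, so that $W_y$ contains all of $K$ over $O_y+\Z^{d-1}$.

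Now cover the compact set $\pi(K')$ by finitely many boxes $O_y$ and order them. Map $x\in K'$ to $\varphi_y(x)$, where $O_y$ is the first box with $\pi(x)\in O_y+\Z^{d-1}$. Two points with the same image have the same projection modulo $\Z^{d-1}$. So they use the same $\varphi_y$, and they coincide.
\end{proof}

In a suitable direction, the hypothesis reduces to an inequality of volumes:

\begin{lemma}
\label{lemma:direction}
Let $v_n=(1,n,\dots,n^{d-1})$. For every polyhedral set $X$ we have $\lambda_{v_n}(X,y)\to\vol(X)$ as $n\to\infty$, uniformly in $y$.
\end{lemma}

\begin{proof}
The function $F(x)=|X\cap(x+\Z^d)|$ on $\R^d/\Z^d$ is Riemann integrable with integral $\vol(X)$, and
\[
\lambda_v(X,\pi_v(x))=\int_0^1F(x+tv)\,dt.
\]
A nonzero integer vector is orthogonal to only finitely many $v_n$. So, for a trigonometric polynomial $H$ and all large $n$, we have $\int_0^1H(x+tv_n)\,dt=\int H$ for every $x$. Now bound $F$ from above and below by trigonometric polynomials with integrals close to $\vol(X)$.
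\end{proof}

\subsection*{Neighborhoods of rational points}

After using two directions, we will be left with finitely many rational points. Their orbits are discrete, so they cannot be moved into an arbitrary open set. However, shears can compress a whole punctured neighborhood of such a point into a narrow cone.

\begin{lemma}
\label{lemma:local}
Let $Z$ be a finite set of rational points, and let $A$ be a polyhedral set that reaches the denominator of each of them. Then $W\setminus Z\preceq A$ for every sufficiently small open polyhedral neighborhood $W$ of $Z$.
\end{lemma}

\begin{proof}
Suppose that $Z$ has $k\ge1$ points of denominator $N$. Choose $p$ of denominator $N$ in the closure of $\inte A$. Near $p$, the set $\inte A$ agrees with $p+\Omega$ for a nonempty open cone $\Omega$. Each of the $k$ points can be moved to $p$ by an element of $G$. Different $N$ give different points $p$, so it suffices to move $k$ copies of a small punctured neighborhood of $p$ to disjoint subsets of $p+\Omega$, using finitely many elements of $G$ that fix $p$.

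Choose linearly independent $w,w'\in\Omega\cap\Z^d$. For each $x\ne0$ there is an integer functional that is positive at $x$ and vanishes on $w$ or on $w'$. By compactness of the sphere, $\R^d$ is covered by finitely many closed rational polyhedral cones $E_i$, each with an integer functional $\ell_i$ that is positive on $E_i\setminus\{0\}$ and vanishes on some $w_i\in\{w,w'\}$. List each cone $k$ times, and consider the shears
\[
\gamma_i(x)=x+m_iN\ell_i(x)\,w_i,\qquad m_i\in\Z_{>0}.
\]
The closed cone $\gamma_i(E_i)$ never contains $w_i$, and its directions converge uniformly to that of $w_i$ as $m_i\to\infty$. Hence we can choose $m_1,m_2,\dots$ in turn so that $\gamma_i(E_i)\setminus\{0\}$ lies in $\Omega$, contains neither $w$ nor $w'$, and misses the earlier images.

Since $\gamma_i$ is the identity modulo $N$, the map $x\mapsto p+\gamma_i(x-p)$ belongs to $G$. We apply it to the part of the neighborhood in $p+E_i$, assigning points that lie in several cones to the first one.
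\end{proof}

Together, these lemmas give the main result of this section. It is in the spirit of the comparison lemma of Glasner and Weiss~\cite{GW} for minimal dynamical systems, although our action is not minimal.

\begin{theorem}
\label{thm:comparison}
Let $A$ and $C$ be polyhedral sets, with $A$ rich. If $\vol(C)<\vol(A)$ and $\nu_N(C)\le\nu_N(A)$ for all $N$, then $C\preceq A$.
\end{theorem}

\begin{proof}
The set $A$ contains rich open polyhedral sets of arbitrarily small volume. Indeed, a small box in $\inte A$ reaches all but finitely many $N$, and for each remaining $N$ we add the part of $\inte A$ in a small box around a suitable point. So there are disjoint open polyhedral sets $U_1,U_2,U_3\subset A$ such that $\vol(U_1)>\vol(C)$, $U_2\ne\emptyset$, and $U_3$ is rich.

By Lemma~\ref{lemma:direction} there is a direction $v$ for which Lemma~\ref{lemma:cavalieri} applies to $\overline C$ and $U_1$. Let $q$ be the resulting integer, and put
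\[
Z_1=\overline C\cap\pi_v^{-1}(\tfrac1q\Z^{d-1}).
\]
This compact set lies in finitely many rational lines parallel to $v$.

By Lemma~\ref{lemma:direction} again, there is a $w$ not parallel to $v$ with $\inf_y\lambda_w(U_2,y)>0$. A line parallel to $w$ meets the $\delta$-neighborhood of $Z_1$ in length $O(\delta)$, and a bounded number of lines contribute to each value of $\lambda_w$. So Lemma~\ref{lemma:cavalieri} applies, in direction $w$, to some compact polyhedral neighborhood $K$ of $Z_1$ and to $U_2$. Let $q'$ be the resulting integer, and put
\[
Y=\pi_w^{-1}(\tfrac1{q'}\Z^{d-1}),\qquad Z=Z_1\cap Y.
\]
Then $Z$ is a finite set of rational points.

We now choose neighborhoods in the reverse order:
\begin{itemize}
\item By Lemma~\ref{lemma:local}, $Z$ has an open polyhedral neighborhood $W$ with $W\setminus Z\preceq U_3$.
\item The compact set $Z_1\setminus W$ lies in the open set $(\inte K)\setminus Y$. So it has an open polyhedral neighborhood $W'$ whose closure lies in $K\setminus Y$. Then $W'\preceq U_2$.
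\item The compact set $\overline C\setminus(W\cup W')$ misses $Z_1$. So $\overline C\setminus(W\cup W')\preceq U_1$.
\end{itemize}
These three sets cover $C\setminus Z$. Hence $C\setminus Z\sim A'$ for some $A'\subset A$. Finally,
\[
\nu_N(A\setminus A')=\nu_N(A)-\nu_N(C\setminus Z)\ge\nu_N(C\cap Z)
\]
for all $N$, so the points of $C\cap Z$ can be moved to distinct points of $A\setminus A'$.
\end{proof}

\section{Cancellation and equidecomposability}
\label{sec:cancellation}

In Euclidean scissors congruence a common summand can be cancelled, by a theorem of Zylev (see~\cite{Sah}). We follow his idea of cancelling one small piece at a time. The extra difficulty here is that a set of small volume can surround all the points of a given denominator.

\begin{theorem}
\label{thm:cancellation}
Let $A,B,C$ be polyhedral sets, with $A$ and $B$ rich. If $A+C\sim B+C$, then $A\sim B$.
\end{theorem}

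\begin{proof}
Call a set $X$ \emph{small} if $\vol(X)<\vol(A)$ and $\nu_N(X)\le\nu_N(A)$ for all $N$. A cube of side $h$ has at most $(hN+1)^d$ points of denominator $N$. So, by Lemma~\ref{lemma:count}(1), cutting $C$ along a fine grid and separating the finitely many points of low denominator partitions it into small sets and single points. Adding some of these parts to $A$ and $B$ keeps both rich, and keeps the small parts small. Thus we can cancel the parts one at a time, and we assume that $C$ is small or a point.

Take a piecewise unimodular bijection $A+C\to B+C$. Let $A_0$ and $A_1$ be the parts of $A$ sent to $B$ and to $C$, respectively. Let $C_0$ and $C_1$ be the parts of $C$ sent to $C$ and to $B$, respectively. Then
\begin{equation}
\label{eq:refine}
A\sim A_0+A_1,\qquad B\sim A_0+C_1,\qquad C_0+A_1\sim C\sim C_0+C_1.
\end{equation}
If $C$ is a point, then $A_1$ and $C_1$ are both empty or both equivalent to $C$, and we are done. So let $C$ be small. By~\eqref{eq:refine},
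\begin{equation}
\label{eq:slack}
\begin{aligned}
\vol(A_0)-\vol(C_0)&=\vol(A)-\vol(C)>0,\\
\nu_N(A_0)-\nu_N(C_0)&=\nu_N(A)-\nu_N(C)\ge0.
\end{aligned}
\end{equation}
In particular $A_0$ has nonempty interior, so it fails to reach only finitely many $N$. Let $Z$ consist of one point of each of these denominators. Since $A$ and $B$ are rich, both $A_1$ and $C_1$ reach all of them. By Lemma~\ref{lemma:local} there is a punctured neighborhood $E$ of $Z$ with
\[
A_1\sim E+A_1',\qquad C_1\sim E+C_1'
\]
for some $A_1'$ and $C_1'$.

Now $A_0+E$ is rich. By~\eqref{eq:slack} and Theorem~\ref{thm:comparison}, there is an $F$ with $A_0+E\sim F+C_0+E$. Therefore
\[
A\sim A_0+E+A_1'\sim F+C_0+E+A_1'\sim F+C_0+A_1\sim F+C.
\]
The same computation with $C_1$ in place of $A_1$ gives $B\sim F+C$.
\end{proof}

Let $[A]$ denote the class of $A$ in the Grothendieck group of our monoid. That is, $[A]=[B]$ means that $A+C\sim B+C$ for some $C$. By a \emph{lattice set} we mean a finite disjoint union of relatively open lattice simplices. The next statement is due to Betke and Kneser~\cite{BK}. We include the short argument.

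\begin{lemma}
\label{lemma:BK}
If $A$ and $B$ are lattice sets with $L_A=L_B$, then $[A]=[B]$.
\end{lemma}

\begin{proof}
All unimodular $k$-simplices are equivalent under $G$. Let $\delta_k$ be the class of the relative interior of one of them. We claim that $[\relint T]$ is an integer combination of $\delta_0,\dots,\delta_d$ for every lattice simplex $T$. We use induction on the dimension and then on the normalized volume.

If $T$ is not unimodular, its affine hull contains a lattice point $w$ whose barycentric coordinates $\mu_i$ are not all integers. Their fractional parts add up to an integer $h\ge1$, and more than $h$ of them are nonzero. Passing to fractional parts and subtracting $1$ from $h-1$ of the nonzero ones, we can assume that $|\mu_i|<1$ for all $i$. Let $T_i$ be obtained from $T$ by replacing its $i$-th vertex with $w$. Its volume is $|\mu_i|$ times that of $T$. The polytope $\conv(T\cup\{w\})$ has the two triangulations
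\[
\{T_i:\mu_i>0\}\qquad\text{and}\qquad\{T\}\cup\{T_i:\mu_i<0\}.
\]
Comparing the two resulting partitions into relatively open simplices proves the claim.

So $[A]=\sum_ka_k\delta_k$ for some integers $a_k$. Counting points gives $L_A(t)=\sum_ka_k\binom{t-1}k$, hence $L_A$ determines the $a_k$.
\end{proof}

\begin{corollary}
\label{coro:qualitative}
Two $d$-dimensional lattice sets in $\R^d$ with the same Ehrhart polynomial are equidecomposable. In particular, this holds for lattice $d$-polytopes.
\end{corollary}

\begin{proof}
Both sets are rich. Apply Lemma~\ref{lemma:BK} and Theorem~\ref{thm:cancellation}.
\end{proof}

\section{Dissections into lifts of polytopes of bounded volume}
\label{sec:dissections}

The compactness arguments above give no control on denominators. To get it, we reduce all lattice $d$-polytopes to finitely many kinds of pieces. A \emph{dissection} of a $d$-polytope is a finite family of $d$-polytopes with disjoint interiors whose union is the polytope. They need not meet face to face. We use three known results:
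\begin{itemize}
\item \emph{The flatness theorem} (see~\cite{KL}). There is a constant $\Flt(k)$ such that every convex body in $\R^k$ that is \emph{hollow}, meaning that it has no interior lattice point, has width at most $\Flt(k)$ with respect to some primitive integer functional.
\item \emph{The Lagarias--Ziegler theorem}~\cite{LZ}. Up to unimodular equivalence, there are finitely many lattice $m$-polytopes with volume below a given bound.
\item \emph{The Knudsen--Mumford--Waterman theorem}~\cite{KKMS,HPPS}. For every lattice polytope $P$ there is a $c\ge1$ such that $c'P$ has a unimodular triangulation for every positive multiple $c'$ of $c$.
\end{itemize}

\begin{definition}
A lattice $d$-polytope is an \emph{$(m,B)$-lift} if some lattice projection $\R^d\to\R^m$ maps it onto a polytope of volume at most $B$.
\end{definition}

Every lattice $d$-polytope is a $(0,1)$-lift, and a $(d,B)$-lift has volume at most $B$. We will raise $m$ one step at a time. The following lemma treats a special shape, in which one fiber contains scaled copies of the others as Minkowski summands. Its last step is the estimate ``volume is at most width times volume of the base'' used in~\cite{BHHS}.

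\begin{lemma}
\label{lemma:hollow}
Let $\pi:\R^d\to\R^m$ be a lattice projection with kernel $V$ of dimension $k\ge1$. Let $R,S_1,\dots,S_m$ be lattice polytopes contained in the fibers over $m+1$ affinely independent points. Suppose that
\[
R=R_0+S,\qquad S=\tfrac1a(S_1+\dots+S_m),
\]
where $a\ge1$, $R_0$ is a polytope of positive dimension, and the direction spaces of $R_0$ and $S$ are complementary in $V$. Then $C=\conv(R\cup S_1\cup\dots\cup S_m)$ has a dissection into $(m+1,B')$-lifts, with $B'=a\Flt(k)\vol(\pi(C))$.
\end{lemma}

\begin{proof}
Each $x\in R$ is uniquely $y+s$ with $y\in R_0$ and $s\in S$. Put $f(x)=\|y\|^2$, a convex quadratic function on $R$. Give height $f(x)$ to each lattice point $x$ of $R$, and height $0$ to the vertices of the $S_i$. We show that the $d$-dimensional cells of the resulting regular subdivision of $C$ are $(m+1,B')$-lifts.

Such a cell $C'$ is the convex hull of the points at which the height minus $u$ is minimal, for some linear functional $u$. Write $X^u$ for the face of a polytope $X$ on which $u$ is maximal, and put
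\[
\mu=\min_{R\cap\Z^d}(f-u),\qquad K=\{x\in R: f(x)-u(x)\le\mu\}.
\]
Then $C'=\conv(\rho_0\cup\dots\cup\rho_m)$ for polytopes $\rho_0\subset K$ and $\rho_i\subset S_i^u$, $i\ge1$.

The minimum of $f-u$ over all of $R$ is attained exactly on $y_u+S^u$, where $y_u$ is the unique minimizer of $\|y\|^2-u(y)$ on $R_0$. So $K$ contains $y_u+S^u$, and hence a translate of each $\frac1aS_i^u$. There are two cases:
\begin{itemize}
\item \emph{$\mu$ equals that minimum.} Then $K=y_u+S^u$ is parallel to a proper rational subspace of $V$, so it has lattice width zero.
\item \emph{$\mu$ is larger.} Then $K$ is a $k$-dimensional convex body in its fiber, and $f-u<\mu$ on its relative interior. By the definition of $\mu$, it is hollow.
\end{itemize}
In both cases there is a primitive functional $\ell$ on $V\cap\Z^d$ for which $K$ has width at most $\Flt(k)$. Then every $\rho_i$ has $\ell$-width at most $a\Flt(k)$. So does every fiber of $C'$, since it has the form $\sum_it_i\rho_i$ with $t_i\ge0$ and $\sum_it_i=1$.

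Extend $\ell$ to an integer functional on $\R^d$. Then $(\pi,\ell):\R^d\to\R^{m+1}$ is a lattice projection. The image of $C'$ lies over $\pi(C)$ and has fibers of length at most $a\Flt(k)$, so its volume is at most $B'$.
\end{proof}

\begin{proposition}
\label{prop:step}
For $0\le m<d$ and $B>0$ there are $c$ and $B'$ such that, for every $(m,B)$-lift $P$, the dilation $cP$ has a dissection into $(m+1,B')$-lifts.
\end{proposition}

\begin{proof}
By triangulating $P$ we can assume it is a simplex. Let $\pi$ be the projection and $V$ its kernel. We cut $P$ in two steps.

First, cut $\pi(P)$ by all hyperplanes spanned by images of vertices of $P$, and triangulate the resulting cells into rational $m$-simplices $\tau$. We claim that every vertex $x$ of $P\cap\pi^{-1}(\tau)$ lies over a vertex of $\tau$. Let $F$ and $\tau'$ be the faces of $P$ and $\tau$ that have $x$ and $\pi(x)$ in their relative interiors. The affine hull of $\pi(F)$ is $\R^m$ or an intersection of cutting hyperplanes. Each of these hyperplanes contains $\pi(x)$ and has $\tau$ on one side, so it contains $\tau'$. If $\tau'$ had positive dimension, $x$ would therefore be the midpoint of a segment in $F\cap\pi^{-1}(\tau')$. This proves the claim.

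Triangulate each $P\cap\pi^{-1}(\tau)$ without new vertices. Each $d$-simplex obtained has the form $T=\conv(\sigma_0\cup\dots\cup\sigma_m)$, where $\sigma_i$ is its face over the vertex $q_i$ of $\tau$. The space $V$ is the direct sum of the direction spaces of the $\sigma_i$, and the fiber of $T$ over $\sum_it_iq_i$ is $\sum_it_i\sigma_i$.

Second, let $I=\{i:\dim\sigma_i>0\}$, which is nonempty, and let $a=|I|$. Put $R=\frac1a\sum_{i\in I}\sigma_i$. For $j\in I$, let $C_j$ be the part of $T$ on which $t_j=\min_{i\in I}t_i$. These parts dissect $T$. The fibers of $C_j$ are
\[
at_jR+\sum_{i\in I\setminus\{j\}}(t_i-t_j)\sigma_i+\sum_{i\notin I}t_i\sigma_i,
\]
so $C_j=\conv(R\cup\bigcup_{i\ne j}\sigma_i)$. Apart from integrality, this is the shape in Lemma~\ref{lemma:hollow}: the $S_i$ are the $\sigma_i$ with $i\neq j$, and $R_0$ is a translate of $\frac1a\sigma_j$.

In barycentric coordinates on $P$, both steps are rational constructions that depend only on the images under $\pi$ of the ordered vertices of $P$. By the Lagarias--Ziegler theorem there are finitely many such configurations up to unimodular equivalence. Fix the construction for each of them, and let $c$ be a common denominator for the barycentric coordinates of all vertices that occur. Then every $cC_j$ is a lattice polytope, and Lemma~\ref{lemma:hollow} gives the statement with $B'=(m+1)\Flt(d-m)\,c^mB$.
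\end{proof}

\begin{corollary}
\label{coro:dissection}
There is a $c_0=c_0(d)$ such that every lattice $d$-polytope has a dissection into $\frac1{c_0}$-unimodular simplices.
\end{corollary}

\begin{proof}
Applying Proposition~\ref{prop:step} for $m=0,\dots,d-1$ dissects a fixed dilation of the polytope into lattice polytopes of bounded volume. These fall into finitely many equivalence classes. So one more fixed dilation gives all of them unimodular triangulations.
\end{proof}

\begin{remark}
For $d=3$ one can take $c_0=2$, by Santos and Ziegler~\cite{SZ}. The analogous statement for covers, in which simplices may overlap, is due to Bruns and Gubeladze~\cite{BG}.
\end{remark}

\section{A denominator that depends only on the dimension}
\label{sec:denominator}

We want to group the simplices of Corollary~\ref{coro:dissection} into bundles of bounded size, and to apply Theorem~\ref{thm:cancellation} to each bundle. Every bundle must then be rich. This needs some care, because a polytope of huge volume can have just $d+1$ points of denominator one.

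\begin{lemma}
\label{lemma:fraction}
There are an integer $c$ and positive numbers $\varepsilon_1,\varepsilon_2,\dots$, depending only on $d$, with the following property. Every lattice $d$-polytope has a dissection into $\frac1c$-unimodular simplices in which, for each $N$, a fraction at least $\varepsilon_N$ of the simplices contain a point of denominator $N$.
\end{lemma}

\begin{proof}
By triangulating with all lattice points, it suffices to treat a lattice simplex $T=\conv\{v_0,\dots,v_d\}$ with $v_1-v_0$ primitive. Let $N_1$ be as in Lemma~\ref{lemma:count}(2), and put $c=c_0\cdot N_1!$.

For $N\le N_1$ let $p_N=v_0+\frac1N(v_1-v_0)$, a point of denominator $N$. Let $p_{N_1+1}=v_0$. The simplices
\[
T_N=\conv\{p_N,p_{N+1},v_2,\dots,v_d\},\qquad 1\le N\le N_1,
\]
dissect $T$, and $\vol(T_N)\ge\vol(T)/(N(N+1))$. Dissect $T_N$ further as follows: as long as a simplex contains a point of $p_N+\Z^d$ that is not one of its vertices, subdivide it stellarly at that point. All vertices lie in $\frac1{N_1!}\Z^d$, so this terminates. Each final simplex $T'$ has a vertex $p\in p_N+\Z^d$, and all points of $p+\Z^d$ in $T'$ are vertices. Now dissect every $T'$ into $\frac1c$-unimodular simplices, by Corollary~\ref{coro:dissection}. We call these the small simplices. They all have the same volume.

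\emph{The case $N\le N_1$.} Let $T'\subset T_N$ and $p$ be as above. Write $T'=p+\{x\in\Omega:h(x)\le1\}$, where $\Omega$ is the tangent cone at $p$ and $h$ is linear. If $[p,p+w]$ is an edge of a small simplex in $T'$, then $cw$ is a nonzero integer vector in $\Omega$. Hence $h(cw)\ge1$, since otherwise $p+cw$ would be a point of $T'$ that is not a vertex. The tangent cones at $p$ of the small simplices in $T'$ containing $p$ cover $\Omega$. So these simplices cover $p+\frac1c(T'-p)$. We can take $\varepsilon_N=c^{-d}/(N(N+1))$.

\emph{The case $N>N_1$.} There are $c^d\,d!\vol(T)$ small simplices, and at least $d!\vol(T)$ points of denominator $N$ in $T$. These points lie in $\frac1{cN}\Z^d$, so each small simplex contains at most $\binom{N+d}d$ of them. We can take $\varepsilon_N=c^{-d}\binom{N+d}d^{-1}$.
\end{proof}

\begin{theorem}
\label{thm:uniform}
There is a $D=D(d)$ such that any two lattice $d$-polytopes with the same Ehrhart polynomial are equidecomposable with $\frac1D$-unimodular pieces.
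\end{theorem}

\begin{proof}
Let $c$ be as in Lemma~\ref{lemma:fraction}. A \emph{tile} is a $\frac1c$-unimodular $d$-simplex with some of its facets removed. The group $\GL_d(\Z)\ltimes\frac1c\Z^d$ is transitive on $\frac1c$-unimodular $d$-simplices and contains $G$ with finite index. So there are finitely many tiles $X_1,\dots,X_t$ up to $G$. Choose $N_2$ such that every tile reaches every $N>N_2$, and put $\varepsilon=\min_{N\le N_2}\varepsilon_N$.

For $a\in\Z^t_{\ge0}$, let $X(a)$ be the disjoint union of $a_i$ copies of each $X_i$. The monoid
\[
M=\{(a,b)\in\Z^{2t}_{\ge0}:[X(a)]=[X(b)]\}
\]
is the intersection of $\Z_{\ge0}^{2t}$ with a subgroup of $\Z^{2t}$. By Gordan's lemma it has a finite set of nonzero generators. The two sides of an element of $M$ have the same volume, hence the same number of tiles. Let $g$ be the maximum of this number over the generators. All these data depend only on $d$.

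Now let $P$ and $Q$ have the same Ehrhart polynomial. Dissect $P$ as in Lemma~\ref{lemma:fraction}, and make the dissection into a partition in the usual way (see~\cite{KV}). That is, choose $y\in\inte P$ outside all facet hyperplanes of the simplices, and give each $x\in P$ to the simplex whose interior contains $x+\eta(y-x)$ for all small $\eta>0$. Each simplex loses the facets whose hyperplanes separate it from $y$, so $P$ is partitioned into tiles. Do the same for $Q$. Let $a$ and $b$ count the tiles of each kind in $P$ and $Q$, and let $n$ be the number of tiles in each of them. By Lemma~\ref{lemma:BK} we have $(a,b)\in M$, so
\[
(a,b)=h_1+\dots+h_s
\]
for generators $h_j$, with $s\le n$.

We group the $h_j$ into bundles. A bundle is rich on both sides as soon as it meets $2N_2$ requirements: for each side and each $N\le N_2$, it contains an $h_j$ that reaches $N$ on that side. By Lemma~\ref{lemma:fraction}, each requirement is met by at least $\varepsilon n/g$ of the $h_j$. Put
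\[
r=\left\lfloor\frac{\varepsilon n}{2gN_2}\right\rfloor.
\]
\begin{itemize}
\item If $r=0$, then $s\le n<2gN_2/\varepsilon$, and we use a single bundle.
\item If $r\ge1$, we form $r$ bundles by picking, for each bundle and each requirement, an unused $h_j$ that meets it. This is possible because $2N_2r\le\varepsilon n/g$. We distribute the remaining $h_j$ evenly. Each bundle receives at most $n/r+1\le4gN_2/\varepsilon+1$ of them.
\end{itemize}
In both cases, $(a,b)$ is a sum of elements $(a',b')\in M$ with $X(a')$ and $X(b')$ rich, taken from a finite list that depends only on $d$.

By Theorem~\ref{thm:cancellation} we have $X(a')\sim X(b')$ for each element of the list. Fix one equidecomposition for each, refined so that every piece lies in a single tile on both sides. Finitely many rational simplices occur in total. By the Knudsen--Mumford--Waterman theorem there is a $D$ such that all of them can be partitioned into relatively open $\frac1D$-unimodular simplices. Moving the tiles back into $P$ and $Q$ by elements of $G$ gives the required equidecomposition.
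\end{proof}

\section{Quasi-period collapse without equidecomposability}
\label{sec:collapse}

In this section $d=2$. We construct an invariant of Dehn type supported at the points of denominator $11$. It comes from Manin's modular symbols~\cite{Manin} of level $11$, but we check what we need directly.

Define $\chi:\Z/11\to\Z$ by $\chi(3)=\chi(4)=1$, $\chi(7)=\chi(8)=-1$, and $\chi=0$ elsewhere. Put $\phi(a,b)=\chi(b/a)$ if $a\ne0$, and $\phi(0,b)=0$. Then
\begin{equation}
\label{eq:manin}
\phi(a,b)=\phi(b,a)=-\phi(-a,b),\qquad\phi(a,b)=\phi(a,a+b)+\phi(a+b,b).
\end{equation}
These identities are clear if $ab=0$. Otherwise they say that $\chi(q)=\chi(1/q)=-\chi(-q)$ and $\chi(q)=\chi(1+q)+\chi(1+1/q)$. This is checked on the six sets $\{q,1/q\}$, which are $\{1\}$, $\{2,6\}$, $\{3,4\}$, $\{5,9\}$, $\{7,8\}$ and $\{10\}$.

For a point $p$ of denominator $11$ let $\Lambda_p=\Z^2+\Z p$. Let $\theta_p:\Lambda_p\to\Z/11$ be the homomorphism with kernel $\Z^2$ and $\theta_p(p)=1$. A cone at $p$ has \emph{type} $(a,b)$ if it is spanned by a basis $w,w'$ of $\Lambda_p$ with $\theta_p(w)=a$ and $\theta_p(w')=b$. The type of a vertex of a polygon is that of its tangent cone. Types are preserved by $G$.

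\begin{lemma}
\label{lemma:invariant}
There is an additive function $\Phi$ on polyhedral sets in $\R^2$ that is invariant under $\sim$ and vanishes on lattice sets. If the non-integer vertices of a convex polygon have types $(a_i,b_i)$, then $\Phi$ takes the value $\sum_i\phi(a_i,b_i)$ on it.
\end{lemma}

\begin{proof}
For each $p$ of denominator $11$, subdivide the tangent cone at $p$ of the closure of $\inte A$ into cones spanned by bases of $\Lambda_p$. Let $\Phi(A)$ be the sum of $\phi$ over the types of all these cones. Any two such subdivisions have a common refinement, obtained from each of them by repeatedly inserting the sum of two adjacent generators. So $\Phi$ is well defined by~\eqref{eq:manin}. It is additive and $G$-invariant by construction, and it vanishes on sets of dimension less than two. A half-plane contributes $\phi(a,b)+\phi(b,-a)=0$, and hence so does the whole plane. Thus only the vertices of a convex polygon contribute.
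\end{proof}

\begin{lemma}
\label{lemma:polygon}
For any finite list of pairs of nonzero residues modulo $11$, there is a rational convex polygon whose non-integer vertices have exactly these types.
\end{lemma}

\begin{proof}
Each such type $(a,b)$ occurs. To see this, map a lattice with basis $w,w'$ onto $\Z/11$ by $w\mapsto a$ and $w'\mapsto b$, identify the kernel with $\Z^2$, and let $p$ be a preimage of $1$. Since $a,b\ne0$, there are integer points $x=p+iw$ and $x'=p+jw'$ with $i,j>0$. Consider the path $x,p,x'$.

For the $k$-th pair in the list, apply an element of $G$ so that $u=(1,k)$ lies in the interior of the cone spanned by $w,w'$ and the path turns left. Let $\ell$ be an integer functional with $\ell(u)=0$ and $\ell(w)<0<\ell(w')$. For large $m$, the shear $y\mapsto y+m\ell(y)u$ makes both steps of the path point to the right, with slopes within $\frac13$ of $k$. Concatenate integer translates of these paths in the order of $k$. The slopes strictly increase along the resulting path, so its convex hull is the required polygon.
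\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:collapse}]
By Lemma~\ref{lemma:polygon} there is a polygon $P$ whose non-integer vertices are five of type $(a,3a)$ and one of type $(a,a)$, for each of the ten nonzero residues $a$. Then $\Phi(P)=50\chi(3)+10\chi(1)=50$. By Lemma~\ref{lemma:invariant}, $P$ is not equidecomposable with a lattice set.

It remains to compute $L_P$. By Brion's theorem (see~\cite{BR}), the sum of $e^{\langle\xi,x\rangle}$ over $x\in tP\cap\Z^2$ equals the sum of the generating functions of the vertex cones of $tP$. At a vertex $p$ of type $(a,b)$, the integer points of that cone are the $tp+iw+jw'$ with $i,j\in\Z_{\ge0}$ and $t+ia+jb\equiv0\pmod{11}$. So its generating function is
\[
\frac1{11}\sum_{\zeta^{11}=1}\frac{\zeta^t\,e^{t\langle\xi,p\rangle}}{(1-\zeta^ae^{\langle\xi,w\rangle})(1-\zeta^be^{\langle\xi,w'\rangle})}.
\]
We obtain $L_P(t)$ by restricting $\xi$ to a generic line and adding the constant terms of the Laurent expansions at $\xi=0$. The integer vertices and the terms with $\zeta=1$ contribute polynomials in $t$. Each $\zeta\ne1$ contributes $\frac1{11}\zeta^t(5\Sigma_3+\Sigma_1)$ in total, where
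\[
\Sigma_q=\sum_{a=1}^{10}\frac1{(1-\zeta^a)(1-\zeta^{qa})}=\frac52-11\,s(q,11)
\]
and $s(q,11)=\frac1{44}\sum_{a=1}^{10}\cot\frac{\pi a}{11}\cot\frac{\pi qa}{11}$ is the Dedekind sum. Dedekind reciprocity gives $s(1,11)=\frac{15}{22}$ and $s(3,11)=\frac3{22}$. So $\Sigma_1=-5$ and $\Sigma_3=1$. The terms with $\zeta\ne1$ therefore cancel, and $L_P$ is a polynomial.
\end{proof}

\begin{thebibliography}{KKMS73}

\bibitem[A+21]{Abney}
F.~Abney-McPeek et al., \emph{Ehrhart-equivalence, equidecomposability, and unimodular equivalence of integral polytopes}, arXiv preprint (2021).

\bibitem[BR15]{BR}
M.~Beck and S.~Robins, \emph{Computing the continuous discretely}, 2nd ed., Springer, 2015.

\bibitem[BK85]{BK}
U.~Betke and M.~Kneser, \emph{Zerlegungen und Bewertungen von Gitterpolytopen}, J. Reine Angew. Math. \textbf{358} (1985), 202--208.

\bibitem[BHHS16]{BHHS}
M.~Blanco, C.~Haase, J.~Hofmann and F.~Santos, \emph{The finiteness threshold width of lattice polytopes}, arXiv:1607.00798.

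\bibitem[BG02]{BG}
W.~Bruns and J.~Gubeladze, \emph{Unimodular covers of multiples of polytopes}, Doc. Math. \textbf{7} (2002), 463--480.

\bibitem[EHS19]{EHS}
J.~Erbe, C.~Haase and F.~Santos, \emph{Ehrhart-equivalent $3$-polytopes are equidecomposable}, Proc. Amer. Math. Soc. \textbf{147} (2019), 5373--5383.

\bibitem[GW95]{GW}
E.~Glasner and B.~Weiss, \emph{Weak orbit equivalence of Cantor minimal systems}, Internat. J. Math. \textbf{6} (1995), 559--579.

\bibitem[Gre93]{Greenberg}
P.~Greenberg, \emph{Piecewise $\mathrm{SL}_2\mathbb{Z}$ geometry}, Trans. Amer. Math. Soc. \textbf{335} (1993), 705--720.

\bibitem[HM08]{HM}
C.~Haase and T.~B.~McAllister, \emph{Quasi-period collapse and $\mathrm{GL}_n(\mathbb{Z})$-scissors congruence in rational polytopes}, Contemp. Math. \textbf{452} (2008), 115--122.

\bibitem[HPPS14]{HPPS}
C.~Haase, A.~Paffenholz, L.~C.~Piechnik and F.~Santos, \emph{Existence of unimodular triangulations -- positive results}, arXiv:1405.1687.

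\bibitem[KL88]{KL}
R.~Kannan and L.~Lov\'asz, \emph{Covering minima and lattice-point-free convex bodies}, Ann. of Math. \textbf{128} (1988), 577--602.

\bibitem[Kan98]{Kantor}
J.-M.~Kantor, \emph{Triangulations of integral polytopes and Ehrhart polynomials}, Beitr\"age Algebra Geom. \textbf{39} (1998), 205--218.

\bibitem[KKMS73]{KKMS}
G.~Kempf, F.~Knudsen, D.~Mumford and B.~Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem[KV08]{KV}
M.~K\"oppe and S.~Verdoolaege, \emph{Computing parametric rational generating functions with a primal Barvinok algorithm}, Electron. J. Combin. \textbf{15} (2008), R16.

\bibitem[LZ91]{LZ}
J.~C.~Lagarias and G.~M.~Ziegler, \emph{Bounds for lattice polytopes containing a fixed number of interior points in a sublattice}, Canad. J. Math. \textbf{43} (1991), 1022--1035.

\bibitem[Liu21]{Liu}
G.~Liu, \emph{Unimodular triangulations of sufficiently large dilations}, arXiv:2112.04654.

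\bibitem[Man72]{Manin}
Yu.~I.~Manin, \emph{Parabolic points and zeta functions of modular curves}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{36} (1972), 19--66.

\bibitem[Sah79]{Sah}
C.-H.~Sah, \emph{Hilbert's third problem: scissors congruence}, Pitman, 1979.

\bibitem[SZ13]{SZ}
F.~Santos and G.~M.~Ziegler, \emph{Unimodular triangulations of dilated $3$-polytopes}, Trans. Moscow Math. Soc. (2013), 293--311.

\bibitem[TW21]{TW}
P.~Turner and Y.~Wu, \emph{Discrete equidecomposability and Ehrhart theory of polygons}, Discrete Comput. Geom. \textbf{65} (2021), 90--115.

\end{thebibliography}

\end{document}
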